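\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{propo}[theo]{Proposition}
\newtheorem*{rmq}{Remark}
\newcommand{\theoremname}{Theorem}
\newtheorem*{namedtheorem}{\theoremname}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BN}{\mathbb N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CN}{\mathcal N}
\newcommand{\FC}{\mathfrak C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Counting simple closed geodesics without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

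\begin{abstract}
We extend Mirzakhani's count of simple closed geodesics to metrics with conjugate points, on every closed oriented surface including the sphere. If no simple geodesic carries a bounded Jacobi field, then the simple closed geodesics of a given type, minimizing or not, are either finite in number or grow like $cL^d$, for an integer $d$ that depends on the metric. The hypothesis is $C^2$-open, and it is $C^{1,\alpha}$-dense for all $\alpha<1/2$. The count rests on an equidistribution theorem for arcs carried by a train track.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g$. Its homeomorphisms act on the simple closed curves, and the orbits are called \emph{types}. For a Riemannian metric $\rho$ and a simple closed curve $\gamma_0$, let $N_\rho(\gamma_0,L)$ be the number of simple closed $\rho$-geodesics of the type of $\gamma_0$ and of length at most $L$. When $\rho$ is hyperbolic and $\gamma_0$ is essential, Mirzakhani \cite{Mir1} proved that there is $c>0$ with
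\begin{equation}\label{Mirz}
\lim_{L\to\infty}\frac{N_\rho(\gamma_0,L)}{L^{6g-6}}=c .
\end{equation}

This theorem has been extended to curves with self-intersections \cite{Mir2}, to other notions of length by Erlandsson, Parlier and Souto \cite{EPS,ES}, and to arcs by Bell \cite{Bell} and Trin \cite{Trin}. The results of \cite{EPS,ES,Trin} allow length to be measured in an arbitrary Riemannian metric. What they count, however, are homotopy classes.

Once there are conjugate points, counting geodesics is a different problem. A homotopy class can contain many simple geodesics, which need not be even locally minimizing, and simple closed geodesics can be contractible. On the sphere there is no class to count, although simple closed geodesics can be arbitrarily long \cite{An}. Colding and Hingston \cite[Theorem 0.4]{CH} found, on every surface, an open set of metrics for which they accumulate on laminations whose ends are not closed. We know of no earlier analogue of \eqref{Mirz} in this setting.

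Some nondegeneracy is needed, as the round sphere shows. We call a smooth metric \emph{tame} if no complete simple geodesic, closed or not, carries a nonzero bounded normal Jacobi field. Negatively curved metrics are tame. The Kupka--Smale condition of \cite{CH} is of the same nature, but it concerns only geodesics that are closed or spiral onto closed ones. Our main result is the following.

\begin{named}{Theorem \ref{Main}}
Let $\rho$ be a tame metric on a closed connected oriented surface, and let $\gamma_0$ be a simple closed curve, possibly contractible. Either $\rho$ has finitely many simple closed geodesics of the type of $\gamma_0$, or there are an integer $d\geq1$ and $c>0$ such that
\[
\lim_{L\to\infty}\frac{N_\rho(\gamma_0,L)}{L^{d}}=c .
\]
In the $C^2$ topology on metrics, the alternative and the exponent $d$ are locally constant, and $c$ is continuous.
\end{named}

There are finitely many types, so the total number of simple closed geodesics obeys the same dichotomy. Every metric can be approximated by metrics to which the theorem applies.

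\begin{named}{Theorem \ref{Dense}}
On every closed connected oriented surface, the tame metrics are open in the $C^2$ topology and dense in the $C^{1,\alpha}$ topology for all $\alpha<1/2$.
\end{named}

\begin{rmq}
We do not know whether tame metrics are $C^2$-dense. On the torus they are not $C^\infty$-dense: by KAM theory, every metric $C^\infty$-close to a flat one has a foliation by simple geodesics, and these carry bounded Jacobi fields.
\end{rmq}

In contrast with \eqref{Mirz}, the exponent is not determined by the topology.

\begin{named}{Corollary \ref{Exponents}}
For every $\Sigma$, every $\gamma_0$ and every $n\geq4$, there is a tame metric for which $d\geq 6g-6+2n$.
\end{named}

Arcs enter the proof because two strands of a simple geodesic cannot run side by side through a pair of conjugate points. A long simple closed geodesic thus consists of a bounded number of exceptional pieces and of a multi-arc carried by a train track. The track is in general not maximal, so the multi-arcs it carries are not seen by the Thurston measure, nor by the equidistribution theorem of \cite{Trin}. We prove in Theorem \ref{Track} that they equidistribute with positive density in the cone of the track. For closed curves, theorems of this kind are due to Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1,DGZZ2}. Like theirs, our argument uses Mirzakhani's idea that ergodicity identifies the limit measures. We get the convergence of the constant from a mixing argument in the style of Margulis. The proof of Theorem \ref{Dense} combines the Herglotz--Wiechert inversion formula, finite horizon configurations of discs as in \cite{DP}, and the anti-integrable limit of \cite{AA}.

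\medskip
Section 2 describes the simple closed geodesics of a tame metric by finitely many combinatorial conditions. Section 3 counts arcs carried by a train track. In Section 4 we count the curves that satisfy such conditions and deduce Theorem \ref{Main}. Theorem \ref{Dense} and Corollary \ref{Exponents} are proved in Section 5.

\section{Simple geodesics}

In this section we collect the dynamical consequences of tameness and use them to encode simple closed geodesics. We refer to \cite{KH} for hyperbolic sets, and to \cite{CB,PH} for laminations and train tracks.

\subsection{Background}

Metrics are smooth and geodesics are complete. A geodesic is \emph{simple} if it has no transverse self-intersection. A Jacobi field is a solution of $J''+KJ=0$, where $K$ is the curvature. The unit vectors tangent to simple geodesics form a compact invariant set $\CS\subset T^1\Sigma$. If $\rho_k\to\rho$ in $C^2$, then limits of simple $\rho_k$-geodesics are simple $\rho$-geodesics.

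\begin{lem}\label{Open}
Tameness is a $C^2$-open condition. If $\rho$ is tame, then $\CS$ is a hyperbolic set of the geodesic flow.
\end{lem}

\begin{proof}
Suppose that $\rho_k\to\rho$ and that $J_k$ is a bounded Jacobi field along a simple $\rho_k$-geodesic. Normalize so that $\sup|J_k|=1$ and $|J_k(0)|\geq1/2$. A subsequence converges to a nonzero bounded Jacobi field along a simple $\rho$-geodesic. For the second statement, a continuous $\mathrm{SL}_2(\BR)$-cocycle over a homeomorphism of a compact metric space is uniformly hyperbolic if and only if it has no nonzero bounded orbit \cite{DFLY}. We apply this over the time-one map.
\end{proof}

Fix a tame metric $\rho$ for the rest of the section. By hyperbolicity there are $\delta_0,a,C>0$ such that the following holds for all metrics $C^2$-close to $\rho$.
\begin{itemize}
\item[(H)] If two orbit segments of length $2T$ stay $\delta_0$-close to $\CS$ and to each other, then their midpoints are $Ce^{-aT}$-close, up to a bounded time shift.
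\end{itemize}
Let $\CR\subset\CS$ be the compact set formed by the simple geodesics without conjugate points.

\begin{lem}\label{NoBigon}
If $\delta_0$ is small enough then, for all metrics $C^2$-close to $\rho$, two geodesic segments that stay $\delta_0$-close to $\CR$ and to each other change sides at most once.
\end{lem}

\begin{proof}
On $\CR$ the stable and unstable Jacobi fields never vanish. Their logarithmic derivatives are continuous, everywhere different solutions $u^\pm$ of $u'+u^2+K=0$. The mean $u=(u^++u^-)/2$ satisfies
\[
u'+u^2+K=-\tfrac14(u^+-u^-)^2<0 .
\]
Smoothing $u$, we get a function that satisfies this strict inequality near $\CR$ for all nearby metrics. The signed distance from one segment to the other solves $y''+\widetilde Ky=0$, with $\widetilde K-K$ small when $\delta_0$ is. This equation has the positive supersolution $\exp\int u$, so $y$ has at most one zero by Sturm comparison.
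\end{proof}

The next lemma is the counting argument of Birman and Series \cite{BS}, in the form that we need. It holds for any background metric.

\begin{lem}\label{Poly}
Fix $\kappa,\delta>0$. Consider all unit speed curves $\gamma:\BR\to\Sigma$ of geodesic curvature at most $\kappa$ that are injective or run around an embedded circle. There is $k$ such that, for $T\geq2$, the segments $\gamma|_{[-T,T]}$ fall into at most $T^k$ classes, and two segments of one class are $\delta$-close in $C^1$ after reparametrization.
\end{lem}

\begin{proof}
Since $\gamma$ does not cross itself, its tangent lines at nearby points are uniformly close. The closure of its set of tangent lines is therefore the graph of a continuous line field over a compact set, and these graphs lie in a compact family for the Hausdorff topology. So it suffices to treat the curves whose graph is close to a given one.

Choose finitely many disjoint short arcs, transverse to the given line field, which all these curves meet at short time intervals. They cut $\gamma|_{[-T,T]}$ into $O(T)$ short disjoint pieces. The pieces belong to a fixed finite set of isotopy classes relative to the arcs, and the pieces of one class form a band of parallel strands. The sequence of arcs met by the segment is determined by the order of the bands along the arcs, the number of strands in each band, and the positions of its endpoints and midpoint. There are polynomially many such data. Segments with the same sequence are $C^0$-close, hence $C^1$-close by the curvature bound.
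\end{proof}

\subsection{Coding the geodesics}

By Lemma \ref{Poly} and (H), the simple geodesics are covered by $T^k$ strips of area $O(e^{-aT})$. Their union is thus a closed set of measure zero. Fix a triangulation by small convex geodesic triangles whose vertices miss this set, and let $\Sigma^\circ$ be the complement of the vertices. Simple geodesics cross the edges transversely, and they enter and leave each triangle through different edges. We take the mesh so small that geodesics crossing the same sequence of edges are $\delta_0$-close. By (H), a simple geodesic is then determined by this sequence, and depends continuously on it. The same holds for nearby metrics.

A \emph{word} is the finite sequence of edges crossed by a path that enters and leaves each triangle through different edges. Let $\FC$ be the set of isotopy classes of simple closed curves in $\Sigma^\circ$ that are not null-homotopic in $\Sigma^\circ$. Each $c\in\FC$ has a cyclic word, of length $|c|$. Let $m_c(\omega)$ be the number of positions at which the word $\omega$ or its reverse can be read in it. The map $c\mapsto m_c$ embeds $\FC$ in the compact space $(\BN\cup\{\infty\})^{\text{words}}$, and we denote its closure by $\overline\FC$. The points of $\FC$ are isolated in $\overline\FC$, since a curve is determined by its intersection numbers with the edges.

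A subset $\CG\subset\FC$ is \emph{local} if it is the trace of an open and closed subset of $\overline\FC$. Equivalently, it is defined by a finite Boolean combination of conditions $m_c(\omega)=j$. A function $\ell$ on $\CG$ is \emph{nearly local} if $\inf\ell(c)/|c|>0$ and if, for every $\varepsilon>0$, there is a finite linear combination $F(c)$ of the numbers $m_c(\omega)$ such that $|\ell(c)-F(c)|\leq\varepsilon|c|$ on $\CG$.

The simple closed geodesics of $\rho$ are in bijection with a subset $\CG(\rho)\subset\FC$, and their lengths define a function $\ell_\rho$ on it.

\begin{propo}\label{Local}
The set $\CG(\rho)$ is local and $\ell_\rho$ is nearly local. For $\rho'$ close to $\rho$ in $C^2$ we have $\CG(\rho')=\CG(\rho)$, and $\ell_{\rho'}/\ell_\rho\to1$ uniformly as $\rho'\to\rho$.
\end{propo}

\begin{proof}
The length of the passage of a simple geodesic through a triangle is a positive continuous function of its bi-infinite sequence of edges and of the metric. This gives the statements on lengths. By compactness of $\overline\FC$, the other statements follow from this claim: \emph{if $\rho_k,\rho_k'\to\rho$, if $\gamma_k\in\CG(\rho_k)$ and $c_k\in\FC$, and if $\gamma_k$ and $c_k$ have the same limit $m\in\overline\FC$, then $c_k\in\CG(\rho'_k)$ for large $k$.}

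Let $\lambda\subset\CS$ be the set of geodesics all of whose words satisfy $m>0$. They are the limits of the strands of $\gamma_k$, so distinct leaves of $\lambda$ are disjoint. Suppose that all the words of a leaf satisfy $m\geq2$. Then two disjoint strands of $\gamma_k$ follow it for longer and longer times. The normalized distance between them subconverges to a positive Jacobi field, so the leaf lies in $\CR$; compare \cite{CH}.

For each $n$ and large $k$, every word of length $n$ in $c_k$ is a word of a leaf of $\lambda$. So $c_k$ defines a periodic pseudo-orbit of the return map to the edges, with jumps tending to zero. By the shadowing theorem \cite[Theorem 18.1.3]{KH}, there is a closed $\rho'_k$-geodesic $\gamma'_k$ with the word of $c_k$, whose strands subconverge to leaves of $\lambda$. We must show that it is simple.

Suppose that it is not, for infinitely many $k$. The word of a simple curve is neither a proper power nor a cyclic permutation of its reverse. So two strands of $\gamma'_k$ with different bi-infinite sequences cross. Orient them in the same direction, and let $\Omega_k$ be their maximal common word around the crossing. Since distinct leaves of $\lambda$ are disjoint, the distance from any crossing in $\Omega_k$ to the ends of $\Omega_k$ tends to infinity.

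As $c_k$ is simple, the two strands are in the same left-right order at both ends of $\Omega_k$. Hence they cross at least twice. Every subword of $\Omega_k$ is read at two positions of $c_k$. Between the two crossings the strands are therefore close to leaves all of whose words satisfy $m\geq2$, and so close to $\CR$. This contradicts Lemma \ref{NoBigon}.
\end{proof}

\section{Counting arcs carried by a train track}

Let $\sigma$ be a connected trivalent train track and let $N$ be an oriented thickening of $\sigma$, foliated by ties. Each switch gives a cusp of $\partial N$, and the arcs of $\partial N$ between cusps are the \emph{sides}. We assume that every component of $\partial N$ contains a cusp.

A \emph{weight} is a real function $w$ on the branches and the cusps such that
\[
w(b)=w(b')+w(b'')+w(e)
\]
at each switch, where $b$ is the large branch, $b',b''$ are the small ones and $e$ is the cusp. A nonnegative integral weight describes a \emph{multi-arc} $\alpha(w)$. This is a disjoint union of arcs and closed curves transverse to the ties, with $w(e)$ endpoints at the cusp $e$. Let $V$ be the space of weights that vanish on the cusps, let $D=\dim V$, and normalize the Lebesgue measure $\vol$ by the integral lattice. We assume that the cone $V^+\subset V$ of weights that are positive on all branches is not empty.

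Fix a nonnegative integral weight $w_0$ that is positive on all branches. Let $X$ be the set of nonnegative integral weights $w$ such that $\alpha(w)$ is the image of $\alpha(w_0)$ under a homeomorphism of $N$ that is the identity on $\partial N$. Then $X\subset w_0+V$, and we define the measures
\begin{equation}\label{nu}
\nu_L=\frac1{L^D}\sum_{w\in X}\delta_{(w-w_0)/L}.
\end{equation}
We say that $\sigma$ is \emph{flat} if there are positive numbers $l(b)$ and $z(e)$, indexed by the branches and the cusps, such that for each side $s$, with ends $e$ and $e'$,
\begin{equation}\label{flat}
\sum_{b\text{ along }s}l(b)=z(e)+z(e').
\end{equation}
Branches are counted with multiplicity in this sum.

\begin{theo}\label{Track}
If $\sigma$ is flat, there is $\kappa>0$ such that $\nu_L\to\kappa\cdot\vol$ in the weak* topology on $V^+$.
\end{theo}

\subsection{Zippered rectangles}

We use the construction of Veech \cite{Ve1,BL}, adapted to arcs. Let $(l,z)$ be a positive solution of \eqref{flat}, and let $w\geq0$ be a weight that is positive on the branches. Take a rectangle of width $l(b)$ and height $w(b)$ for each branch. Take one of width $z(e)$ and height $w(e)$ for each cusp, and call it the \emph{zipper} of $e$. Glue the vertical sides as prescribed by the switches, and glue the two horizontal sides of each zipper to the two sides of $N$ that start at its cusp. By \eqref{flat} this uses up all horizontal sides. The far ends of the zippers are left free.

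Sliding a switch horizontally changes $(l,z)$ but not the surface. Let $U$ be the open convex cone of positive solutions of \eqref{flat} modulo sliding. We denote the surface by $S(u,w)$, with $u\in U$. Two such surfaces are identified if they differ by an oriented isometry that preserves the horizontal direction and the labels of the zippers. We fix representatives $(l,z)$ that depend continuously on $u$.

For $v\in V^+$ the zippers are segments, and $\pi(u,v)=S(u,v)$ is a closed half-translation surface. It has one marked point for each component of $\partial N$, and the horizontal separatrices are labelled by the cusps. Thus $\pi$ maps $Y=U\times V^+$ to a connected finite cover $Q$ of a stratum of quadratic differentials, of arbitrary area. The variables $u$ and $v$ are the real and imaginary parts of period coordinates. In particular $U$ is an open cone in a copy of $V$, and $\pi$ is a local diffeomorphism that takes Lebesgue measure to the Masur--Veech measure $\mu$. The Teichm\"uller and horocycle flows are given by
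\[
a_t(u,v)=(e^tu,e^{-t}v),\qquad h_\tau(u,v)=(u+\tau v,v).
\]

\begin{named}{Theorem}[Masur, Veech, Masur--Smillie \cite{Ma,Ve1,Ve2,MS}]
On the unit area locus of a connected component of a stratum, the Masur--Veech measure is finite and the Teichm\"uller flow is ergodic.
\end{named}

Hopf's argument for ergodicity applies unchanged to connected finite covers. A finite cover of $\mathrm{SL}_2(\BR)$ acts on $Q$, so by the Howe--Moore theorem $a_t$ and $h_\tau$ are mixing on each level set of the area. The set $\pi(Y)$ is open and invariant under $a_t$ and under scaling, so it has full measure.

\begin{lem}\label{Change}
Suppose that $\pi(u,v)=\pi(u',v')$, and that $u,u'$ have representatives with $z\geq z'$. Then there is a linear automorphism $M$ of the space of weights, with $Mv=v'$, such that:
\begin{enumerate}
\item $M$ preserves the integral lattice and the values on cusps, and it takes nonnegative weights to nonnegative weights;
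\item for integral $w\geq0$, we have $w\in X$ if and only if $Mw\in X$;
\item $S(u,w)=S(u',Mw)$ for all $w\geq 0$ that are positive on the branches.
\end{enumerate}
Near $(u,v)$, the change of coordinates is the product of $M$ and of a volume preserving linear map in $u$.
\end{lem}

\begin{proof}
The decomposition into rectangles is recovered from the flat surface by cutting along the zippers and along the vertical segments through their tips. Shorten the zippers from $z$ to $z'$, one at a time. The track changes by finitely many shifts and folds, which occur when the width of a branch reaches zero. These moves are determined by the widths alone. Each of them acts on weights by a unimodular map that extends the arcs along the zippers, and it changes neither $S(u,w)$ nor the isotopy class of the multi-arc. The final track is identified with $\sigma$, with the same labels on the cusps. This identification is a homeomorphism of $N$, which we may take to be the identity on $\partial N$. The last statement holds because changes of period coordinates are unimodular.
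\end{proof}

\begin{lem}\label{Inj}
Let $K\subset Y$ be a compact set on which $\pi$ is injective. Then $(u,w)\mapsto S(u,w)$ is injective on the set of pairs with $w\geq0$ that are close enough to $K$.
\end{lem}

\begin{proof}
Consider sequences $(u_k,w_k)$ and $(u'_k,w'_k)$ that define the same surfaces and converge to $y,y'\in K$. The isometries subconverge, away from the marked points, to an isometry between $\pi(y)$ and $\pi(y')$. Hence $y=y'$, and the lengths of corresponding zippers differ by $o(1)$. The isometries take zippers to zippers. For large $k$ the two decompositions thus differ by a small sliding of the switches, and the two pairs are equal.
\end{proof}

\subsection{Convergence of the measures}

The measures $\nu_L$ are bounded by rescaled lattice counting measures. So they are precompact, and each accumulation point is $f\cdot\vol$ with $0\leq f\leq1$.

\begin{propo}\label{Const}
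The function $f$ is almost everywhere constant on $V^+$.
\end{propo}

\begin{proof}
By Lemma \ref{Change}, we have $f(Mv)=f(v)$ for almost all $v$ and for all the countably many maps $M$. Put $F(u,v)=f(v)$. Fix $\tau\in\BR$, and let $y,y'\in Y$ lie over $q$ and $h_\tau q$, where $q$ is typical.

By ergodicity there are $t_k\to\infty$ and points $y_k$ in a compact subset of $Y$ with $\pi(y_k)=a_{-t_k}q$. For large $k$ the two points
\[
a_{t_k}y_k\qquad\text{and}\qquad h_\tau a_{t_k}y_k=a_{t_k}h_{\tau e^{-2t_k}}y_k
\]
belong to $Y$. They lie over $q$ and $h_\tau q$, they have the same second coordinate, and their zippers are arbitrarily long. Lemma \ref{Change} relates them to $y$ and $y'$, so $F(y)=F(y')$.

The case $\tau=0$ shows that $F$ descends to $Q$. The general case shows that it is invariant under the horocycle flow, and hence a function of the area. But scaling $u$ changes the area and does not change $F$.
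\end{proof}

\begin{proof}[Proof of Theorem \ref{Track}]
Let $\kappa^-$ and $\kappa^+$ be the smallest and the largest constants that occur in Proposition \ref{Const}. Let $K\subset Y$ be compact and let $K'=U'\times V'\subset Y$ be a compact box, with $\pi$ injective on each of them. Let $C$ be a fundamental cell of the lattice of $V$. For a large $L$ put
\[
C_w=\frac{w-w_0+C}{L},\qquad \Omega_L=K\cap\Big(U\times\bigcup_{w\in X}C_w\Big).
\]
We follow the points of $\Omega_L$ for a long time $t$. Below, implicit constants depend on $K$ and $K'$ but not on $t$ or $L$.

Suppose that $(u,v)\in\Omega_L$, that $v\in C_w$, and that $a_t\pi(u,v)=\pi(u',v')$ with $(u',v')\in K'$. For large $t$, Lemma \ref{Change} gives $M$ with $v'=e^{-t}Mv$. Then $w'=Mw$ belongs to $X$, and $S(u',w')=S(e^tu,w)$. Comparing areas in Lemma \ref{Change}(3), we see that $M$ has norm $O(e^t)$ on the span of $V$ and $w_0$, which is spanned by nonnegative weights. As $w-Lv$ is bounded, $(w'-w_0)/(Le^t)$ lies in the $O(1/L)$-neighborhood $V'_L$ of $V'$.

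For each $(u,w)$ for which such a $v$ exists, choose one of the resulting pairs $(u',w')$, measurably. The surface $S(u',w')$ determines $S(u,w/L)$. By Lemma \ref{Inj} the map $(u,w)\mapsto(u',w')$ is thus injective, once $L$ is large in terms of $K$. It is piecewise linear in $u$, with Jacobian $e^{Dt}$. Since $\vol(C_w)=L^{-D}$, comparing volumes in $u$ gives
\[
\vol(U')\,\nu_{Le^t}(V'_L)\ \geq\ \mu\big(\pi(\Omega_L)\cap a_{-t}\pi(K')\big).
\]
Let $t\to\infty$ along a sequence that realizes $\kappa^-$. By mixing,
\begin{equation}\label{key}
\kappa^-\vol(U')\vol(V'_L)\ \geq\ \int_{\pi(K')}E\big(\mathbf 1_{\pi(\Omega_L)}\big)\,d\mu ,
\end{equation}
where $E$ denotes the average over the level sets of the area.

The surfaces whose area occurs in $\pi(K')$ form a set of finite measure. Given $\varepsilon>0$, we can choose $K$ so that $\pi(K)$ covers this set up to measure $\varepsilon$. Now let $L\to\infty$ along a sequence that realizes $\kappa^+$. Then $\mathbf 1_{\Omega_L}$ converges weakly to $\kappa^+\mathbf 1_K$, and \eqref{key} gives
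\[
\kappa^-\mu(\pi K')\geq\kappa^+\big(\mu(\pi K')-\varepsilon\big).
\]
Hence $\kappa^-=\kappa^+$.

It remains to show that $\kappa^->0$. Take a typical $y\in Y$, whose horizontal foliation is minimal, and apply Lemma \ref{Change} to $a_{t_k}y_k$ and $y$ as in Proposition \ref{Const}. For large $k$, each rectangle of the first decomposition crosses each rectangle of the second. So we get a map $M_0$ with $(M_0w)(b)\geq\sum_{b'}w(b')$ for all branches $b$ and all $w\geq0$. The weights $w_j=M_0^jw_0\in X$ tend to infinity, and the ratios of their values on branches stay bounded. Along a subsequence, $w_j/\|w_j\|\to v_*\in V^+$. Take for $K=K'$ a small box around a point $(u_*,v_*)$, and take $L=\|w_j\|$ with $j$ large. Then $\Omega_L$ has positive measure, so the right side of \eqref{key} is positive.
\end{proof}

\section{Proof of the main theorem}

We return to the triangulated punctured surface $\Sigma^\circ$. As an auxiliary tool, we give it a complete hyperbolic metric of finite area in which the edges are geodesic. We will cover a local set of curves by finitely many families, to each of which Theorem \ref{Track} applies.

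Let $m\in\overline\FC$ be the limit of a sequence of distinct curves $c_k$. Their Hausdorff limit is the geodesic lamination $\lambda$ whose words are those with $m>0$. The \emph{multiplicity} of a leaf is the infimum of $m$ over its words. The leaves of infinite multiplicity form a sublamination $\lambda_0$, whose words are those with $m=\infty$. It contains every minimal component of $\lambda$. By the structure theorem for geodesic laminations, $\lambda\setminus\lambda_0$ consists of finitely many isolated leaves whose ends accumulate on $\lambda_0$.

A simple geodesic that comes close to a closed leaf has to cross its collar. Hence leaves of $\lambda$ spiral onto each closed leaf from both sides, with the same total multiplicity. A nearby curve merges with the closed leaf, follows it, and leaves on the other side. Seen in the direction of travel, either it always passes from left to right or it always passes from right to left. We call this the \emph{handedness} of the closed leaf.

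Let $\Lambda_1,\dots,\Lambda_p$ be the connected components of $\lambda_0$. If $\Lambda_i$ is a closed leaf, let $N_i$ be a thin annulus around it. Otherwise, let $N_i$ be a thin train track neighborhood, obtained by thickening $\Lambda_i$ and filling its spikes beyond some point, and let $\sigma_i$ be its trivalent track. Each leaf of $\lambda\setminus\lambda_0$ meets the complement of the $N_i$ in a compact arc that ends at cusps or on annuli. Let $\beta$ be the union of these arcs, each repeated according to its multiplicity.

Given an integer $B$, the \emph{pattern} $P\subset\FC$ is the set of curves made of $\beta$ and of a multi-arc in each $N_i$, as follows. If $N_i$ is an annulus, the multi-arc crosses it and spirals at least $B$ times in the direction given by $\lambda$. Otherwise, it is carried by $\sigma_i$ with weight at least $B$ on every branch. The coordinates of a curve in $P$ are these weights, together with one twisting number for each annulus. Distinct coordinates give distinct curves. Let $D(m)\geq1$ be the number of annuli plus the sum of the dimensions of the spaces $V(\sigma_i)$.

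\begin{lem}\label{Pattern}
The pattern $P$ contains all the curves of some neighborhood of $m$. It is contained in any prescribed neighborhood of $m$ if the $N_i$ are thin enough and $B$ is large enough. Each $\sigma_i$ has a cusp on every boundary component, and $V^+(\sigma_i)\neq\emptyset$.
\end{lem}

\begin{proof}
A curve $c$ close to $m$ is Hausdorff close to $\lambda$. The number of its strands along an arc of $\beta$ is $m_c(\omega)$, for a long word $\omega$ of the corresponding leaf, and so it equals the multiplicity. Its weights and twisting numbers are large, since $m=\infty$ on $\lambda_0$. Thus $c\in P$.

Conversely, fix $n$. If the $N_i$ are thin enough, each strand of a curve $c\in P$ that meets a tie follows, for $n$ letters in both directions, every leaf of $\lambda_0$ that meets this tie. Let $\omega$ have length at most $n$. If $m(\omega)=\infty$, then $m_c(\omega)\geq B$. If $m(\omega)<\infty$, then $\omega$ can only be read inside $\beta$. In that case $m_c(\omega)$ is the same for all $c\in P$, and it equals $m(\omega)$ because $c_k\in P$ for large $k$.

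A boundary component of $N_i$ without cusps would come from a closed leaf onto which $\lambda_0$ spirals from one side only. This is impossible, since the total multiplicities on the two sides agree. Finally, the weights of $c_k$ tend to infinity on every branch of $\sigma_i$ and are constant on the cusps. So the polyhedron of nonnegative weights with these values on the cusps has a recession direction that is positive on every branch.
\end{proof}

The tracks $\sigma_i$ need not be flat. The obstruction comes from closed leaves of opposite handedness, and Dehn twists remove it.

\begin{propo}\label{Flatten}
If $\Lambda=\Lambda_i$ is not a closed leaf, it has arbitrarily thin neighborhoods whose track $\sigma$ satisfies the conclusion of Theorem \ref{Track}, for every $w_0$.
\end{propo}

\begin{proof}
Assume first that all the closed leaves of $\Lambda$ have the same handedness. Let $\tau_1,\tau_2,\dots$ be the tracks of a nested sequence of neighborhoods shrinking to $\Lambda$. They are obtained by pushing the cusps down the spikes, so their sides and cusps correspond. We show that $\tau_j$ is flat for large $j$.

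If $\tau_j$ is not flat, Stiemke's theorem of the alternative gives a function $y$ on the sides such that the numbers
\[
W(b)=y(s)+y(s'),\qquad W(e)=-y(s)-y(s')
\]
are nonnegative and not all zero. Here $s,s'$ are the two sides adjacent to the branch $b$ or to the cusp $e$. The inequalities persist when $y$ is composed with an odd nondecreasing function. Since $y=\int_0^\infty\sgn(y)\mathbf 1_{\{|y|>r\}}\,dr$, we may assume that $y$ takes values in $\{0,\pm1\}$. If infinitely many $\tau_j$ are not flat, then one such $y$ serves for infinitely many $j$.

The function $W$ satisfies the switch conditions, so it defines a multi-arc carried by $\tau_j$. Extend it along the spikes to the cusps of $\tau_1$. The values of $W$ telescope along a tie of $\tau_1$, so the extended multi-arc has weight $y(s)+y(s')\leq2$ on each branch of $\tau_1$. In particular it does not depend on $j$. For large $j$ it is too short to reach the cusps of $\tau_j$, so $W(e)=0$ for all $e$. It is then a nonempty multicurve carried by all the $\tau_j$, and hence it consists of closed leaves of $\Lambda$.

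Since $V^+(\tau_j)\neq\emptyset$, some oriented closed curve carried by $\tau_j$ crosses one of these leaves. At a point $x$ of this curve, let $H(x)$ be the value of $y$ on the side to the left of $x$, minus the number of strands of $\alpha(W)$ between this side and $x$. As $W(e)=0$, the function $H$ does not change at switches. It decreases by one when the curve crosses $\alpha(W)$ from left to right, and it increases by one in the opposite case. All the crossings are of the same kind, so $H$ cannot return to its initial value. This contradiction settles the first case.

In general, choose disjoint collars of the closed leaves, inside a fixed neighborhood $N$, which $\Lambda$ meets only in their cores and in finitely many spiralling half-leaves. Reversing the spiralling inside some of the collars gives a lamination $\Lambda^*$ whose closed leaves have the same handedness. Take thin tracks $\sigma$ and $\sigma^*$ for $\Lambda$ and $\Lambda^*$ that agree outside the collars, and extend all arcs along the spikes to $\partial N$.

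A multi-arc carried by either track is described by its weights outside the collars and by one Dehn--Thurston twisting number $t_j$ for each collar. It is carried with positive weights as soon as the outer weights are positive and the numbers $\pm t_j$ are large compared with them, the signs being given by the handedness. In particular $V^+(\sigma^*)\neq\emptyset$, and the first case shows that $\sigma^*$ is flat if it is thin enough.

The Dehn twist about the $j$th core adds to $t_j$ the number of strands that cross the collar. So a suitable multitwist takes $w_0$, and any given compact subset of $V^+(\sigma)$, to weights that are positive on the branches of $\sigma^*$. A multitwist is a unimodular affine map of the coordinates, and it preserves orbits of multi-arcs. Theorem \ref{Track} for $\sigma^*$ therefore gives the same conclusion for $\sigma$.
\end{proof}

We can now count the curves in any local set.

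\begin{theo}\label{LocalCount}
Let $\CO\subset\FC$ be an orbit of the pure mapping class group of $\Sigma^\circ$. Let $\CG\subset\FC$ be local and let $\ell$ be nearly local on $\CG$. Either $\CG\cap\CO$ is finite, or there are an integer $d\geq1$ and $\mathfrak c>0$ such that
\[
\lim_{L\to\infty}\frac{\#\{c\in\CG\cap\CO\mid\ell(c)\leq L\}}{L^d}=\mathfrak c .
\]
\end{theo}

\begin{proof}
Assume that $\CG\cap\CO$ is infinite, and let $m$ be one of its accumulation points. By Lemma \ref{Pattern} there are a pattern $P$ and an open and closed neighborhood $\CN$ of $m$ with
\[
\CN\cap\FC\subset P\subset\CG .
\]
We take the tracks of $P$ as in Proposition \ref{Flatten}.

Whether multi-arcs $\alpha_i\subset N_i$ form with $\beta$ a curve of $\CO$ depends only on their orbits under the homeomorphisms of $N_i$ that fix $\partial N_i$ pointwise. Only finitely many orbits can occur, since $\alpha_i$ has fixed endpoints and either has no closed component or is a single closed curve. In an annulus, an orbit is an arithmetic progression of twisting numbers. In the other $N_i$ it equidistributes by Proposition \ref{Flatten}. Thus $P\cap\CO$ is a nonempty finite disjoint union of products of sets that equidistribute with positive density. After rescaling by $L$, it equidistributes with positive density in a polyhedral cone of dimension $D(m)$. No mass accumulates on the boundary of the cone, since the points lie in a translated lattice.

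Each function $c\mapsto m_c(\omega)$ is piecewise affine in the coordinates of $P$, with finitely many polyhedral pieces. Indeed, the strands that read $\omega$ form an interval whose endpoints are maxima and minima of affine functions. So if $\CG'$ is local and $F$ is a finite linear combination of these functions that is comparable to $|c|$ on $\CG$, then
\begin{equation}\label{polyhedral}
L^{-D(m)}\,\#\{c\in P\cap\CO\cap\CG'\mid F(c)\leq L\}
\end{equation}
has a finite limit. For $\CG'=\FC$ this limit is positive.

By compactness, finitely many neighborhoods $\CN_1,\dots,\CN_r$, of points $m_1,\dots,m_r$, cover all but finitely many curves of $\CG\cap\CO$. Let $d=\max D(m_j)$. Apply \eqref{polyhedral} in the $j$th pattern to the local set given by $\CN_j\setminus\bigcup_{i<j}\CN_i$, and sum over $j$. We find that
\[
L^{-d}\,\#\{c\in\CG\cap\CO\mid F(c)\leq L\}
\]
converges. The limit is positive, because $\CG$ contains a pattern of dimension $d$. Finally, for every $\varepsilon>0$ there is such an $F$ with $F\leq\ell\leq(1+\varepsilon)F$ on $\CG$, so the same holds for $\ell$.
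\end{proof}

\begin{theo}\label{Main}
Let $\rho$ be a tame metric on a closed connected oriented surface, and let $\gamma_0$ be a simple closed curve, possibly contractible. Either $\rho$ has finitely many simple closed geodesics of the type of $\gamma_0$, or there are an integer $d\geq1$ and $c>0$ such that
\[
\lim_{L\to\infty}\frac{N_\rho(\gamma_0,L)}{L^{d}}=c .
\]
In the $C^2$ topology on metrics, the alternative and the exponent $d$ are locally constant, and $c$ is continuous.
\end{theo}

\begin{proof}
The curves of $\FC$ that have the type of $\gamma_0$ in $\Sigma$ form finitely many orbits $\CO$. By Proposition \ref{Local}, Theorem \ref{LocalCount} applies to $\CG(\rho)$, to $\ell_\rho$ and to each of these orbits. We add the counts. For a nearby metric the set of curves is the same and the ratio of the lengths is uniformly close to $1$, which gives the last statement.
\end{proof}

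\section{Density of tame metrics}

We now perturb an arbitrary metric. The perturbation deflects each geodesic at short time intervals, by an angle that is small but varies rapidly with the geodesic. This creates hyperbolicity away from a thin set, and we arrange for the simple geodesics to miss that set.

\begin{theo}\label{Dense}
On every closed connected oriented surface, the tame metrics are open in the $C^2$ topology and dense in the $C^{1,\alpha}$ topology for all $\alpha<1/2$.
\end{theo}

\subsection{Lenses}

\begin{lem}\label{Discs}
Let $\alpha<1$. Every metric $\rho$ can be approximated in $C^{1,\alpha}$ by a metric $\rho_1$ with the following property. There are $\ell_0>0$, finitely many disjoint closed Euclidean discs $B_i\subset(\Sigma,\rho_1)$ of radii $R_i<\ell_0/100$, and numbers $0<a_i<b_i<R_i$ such that:
\begin{enumerate}
\item the injectivity radius is at least $10\ell_0$;
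\item every geodesic segment of length $\ell_0$ crosses some $B_i$ along a chord whose distance to the center lies in $(a_i,b_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\ell_0$ so that (1) holds for all metrics that are $C^1$-close to $\rho$ and have curvature at most $2\max|K|+1$ in absolute value. Let $\Gamma$ be the $1$-skeleton of a triangulation of mesh less than $\ell_0/100$. Let $\psi$ be a cut-off function, equal to $1$ near $\Gamma$ and supported in a very thin neighborhood of it. Let $\psi_0$ be a fixed bump function of integral $1$ supported away from $\Gamma$. Solve
\[
\Delta\varphi=\psi K-\Big(\int\psi K\Big)\psi_0,\qquad\int\varphi=0 .
\]
The right side is small in $L^p$ for any fixed $p<\infty$, so $\varphi$ is small in $C^{1,\alpha}$. The curvature of $\rho_1=e^{2\varphi}\rho$ is $e^{-2\varphi}(K-\Delta\varphi)$. It satisfies the above bound and vanishes near $\Gamma$.

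Make $\Gamma$ polygonal inside the flat region. Cover it by small closed discs with disjoint interiors: one at each vertex, and a chain of tangent discs along each edge. A geodesic segment of length $\ell_0/10$ meets $\Gamma$. A slightly longer one then meets one of the open discs, unless it passes through a point of tangency perpendicularly to $\Gamma$. Near each of these finitely many points, add a tiny disc centered on the perpendicular.

Now every segment of length $\ell_0/5$ meets an open disc. By compactness this remains true if we shrink the discs slightly to make them disjoint, and then move them slightly so that no three centers lie on a segment of length $\ell_0$. A segment of length $\ell_0$ crosses three different discs, and it misses the center of one of them. Compactness gives $a_i$ and $b_i$.
\end{proof}

An oriented line in a Euclidean disc of radius $R$ is described by its direction $\theta$ and by its signed distance $s$ to the center. A metric on the disc that is Euclidean near the boundary is a \emph{lens with deflection $\Theta$} if a geodesic entering along the line $(s,\theta)$ leaves along the line $(s,\theta+\Theta(s))$.

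\begin{lem}\label{Lens}
Fix $A>0$, $\alpha<1/2$ and a compact subset of $\{0<|s|<R\}$. Let $\Theta$ be a smooth odd function supported in this set, with $|\Theta'|\leq A$ and $|\Theta|\leq h$. If $h$ is small, there is a smooth lens with deflection $\Theta$ that is $O(h^{1/2-\alpha})$-close to the Euclidean metric in $C^{1,\alpha}$.
\end{lem}

\begin{proof}
In polar coordinates $(r,\phi)$, consider the metric
\[
\big(1+r^2G(r^2)\big)^2dr^2+r^2d\phi^2 ,
\]
where $G$ is smooth, small, and zero near $R^2$. It is smooth at the origin. By Clairaut's relation, a geodesic with angular momentum $s$ descends to $r=|s|$ and comes back. The polar angle that it sweeps exceeds the Euclidean one by
\[
s\int_{s^2}^\infty\frac{G(x)\,dx}{\sqrt{x-s^2}} .
\]
By Abel's inversion formula, this equals $\Theta(s)$ if
\[
G(x)=-\frac1\pi\int_x^\infty\frac{P'(y)\,dy}{\sqrt{y-x}},\qquad\text{where }P(y)=\frac{\Theta(\sqrt y)}{\sqrt y}.
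\]

We have $P=O(h)$ and $P'=O(1)$. The second bound shows that $G$ is bounded in $C^{1/2}$. Splitting the integral at $y=x+h$ and integrating by parts gives $G=O(\sqrt h)$. Hence $\|G\|_{C^\alpha}=O(h^{1/2-\alpha})$. Near $x=0$, all the derivatives of $G$ are $O(h)$.

Now take $\tilde r=\int_0^r(1+x^2G(x^2))\,dx$ as the radial coordinate, corrected by a small smooth function outside the support of $G$ so that $\tilde r=r$ near the boundary. Up to a small smooth term, the metric is $d\tilde r^2+r(\tilde r)^2d\phi^2$. The function $r(\tilde r)-\tilde r$ is $O(h^{1/2-\alpha})$ in $C^{1,\alpha}$, and it is odd and small in $C^\infty$ near the origin.
\end{proof}

\subsection{The perturbation}

\begin{proof}[Proof of Theorem \ref{Dense}]
Openness is Lemma \ref{Open}. For density, start with $\rho_1$ as in Lemma \ref{Discs}. We will choose a large $A$, then a small $\eta$, then a small vector $t=(t_i)$, and finally a small $\beta$.

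Let $Z_i$ be an odd continuous sawtooth function supported in $a_i\leq|s|\leq b_i$, with slopes $A$ and $-A$ on alternating intervals of equal length at most $\eta$. Let $Z_{i,\beta}$ be obtained by smoothing it within distance $\beta$ of its corners, keeping the slope in $[-A,A]$. Let $\chi_i$ be a smooth odd function that is compactly supported in $\{0<|s|<R_i\}$ and equal to $1$ near $[a_i,b_i]$. Let $\rho_{t,\beta}$ be the metric obtained by inserting in each $B_i$ the lens with deflection
\[
Z_{i,\beta}+t_i\chi_i .
\]
For fixed $A$ and small $\eta$ and $t$, it is as close as we wish to $\rho_1$ in $C^{1,\alpha}$, uniformly in $\beta$.

A passage of a geodesic through $B_i$ is \emph{effective} if $a_i-\beta\leq|s|\leq b_i+\beta$. It is \emph{critical} if $s$ is within $\beta$ of a corner of $Z_i$. Between effective passages a geodesic undergoes only the small smooth deflections $t_i\chi_i$. By Lemma \ref{Discs}, the time between consecutive effective passages is therefore at most $2\ell_0$. The time between any two passages is bounded below, and it is at least $5\ell_0$ if they are through the same disc.

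Number the effective passages of a geodesic. Let $i(j)$ and $s_j$ be the disc and the signed distance of the $j$th one. Changing $\theta$ with $s$ fixed produces a Jacobi field that vanishes at the point of the line closest to the center. As $\rho_1$ has no conjugate points at distance $3\ell_0$ or less, such a change moves the next value of $s$ at a definite rate. So the directions in which the geodesic leaves and enters the disc $B_{i(j)}$ are locally smooth functions $\Phi_j(s_j,s_{j+1},t)$ and $\Psi_j(s_{j-1},s_j,t)$, and
\begin{equation}\label{orbit}
Z_{i(j),\beta}(s_j)=\Phi_j(s_j,s_{j+1},t)-\Psi_j(s_{j-1},s_j,t)-t_{i(j)}\chi_{i(j)}(s_j).
\end{equation}
By compactness, the right side is defined on neighborhoods of uniform size, and its first derivatives are bounded by a constant $C_0\geq1$. Both the size and $C_0$ are independent of $A$, $\eta$ and $\beta$. There is also such a constant $C_1$ with the following property: a segment of length $6\ell_0n$ has at most $C_1n$ passages, and at least $n$ effective ones on each side of its midpoint. We fix $A$ so large that $\varepsilon=4C_0/A$ satisfies
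\[
12C_0\varepsilon\leq1\qquad\text{and}\qquad2^{C_1}\varepsilon<1 .
\]

\smallskip
\emph{Step 1: a geodesic without critical passages has no nonzero bounded Jacobi field.} A bounded Jacobi field gives a bounded sequence of variations $y_j$ of the $s_j$. Differentiating \eqref{orbit}, we get
\[
A|y_j|\leq C_0\big(|y_{j-1}|+|y_j|+|y_{j+1}|\big).
\]
As $A>3C_0$, taking suprema shows that all the $y_j$ vanish. The directions then do not vary either, so the field is zero.

\smallskip
\emph{Step 2: for almost all small $t$ and all large $k$, no simple geodesic of $\rho_{t,1/k}$ has a critical passage.} Fix a disc $B_i$ and a corner of $Z_i$. Let $E$ be the Borel set of those $t$ such that, for infinitely many $k$, some simple geodesic of $\rho_{t,1/k}$ has a critical passage at this corner. By Fubini's theorem it suffices to show that $E$ is null on each line parallel to the $t_i$-axis.

Fix such a line and a large integer $n$. For each $t\in E$ on the line, choose such a geodesic with $\beta=1/k\leq\varepsilon^n$, and consider its segment of length $6\ell_0n$ centered at the critical passage, which we number $0$. The metrics $\rho_{t,\beta}$ are uniformly bounded in $C^1$, so these curves have uniformly bounded geodesic curvature for $\rho_1$. Apply Lemma \ref{Poly} with $\delta$ much smaller than the teeth and than the neighborhoods above. It sorts the segments into $n^{O(1)}$ classes.

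Record, for each passage, whether it is effective and, if so, a linear piece of the sawtooth, of slope $\pm A$, that lies within $\beta$ of it. Within a class there are at most two possibilities for each passage. We obtain at most $n^{O(1)}2^{C_1n}$ subclasses.

Take two segments in one subclass, with parameters $t$ and $t'$, and let $y_j=s_j-s'_j$. In \eqref{orbit} we may replace the left side by the recorded linear function, with an error $O(\varepsilon^n)$. Subtracting the two equations gives, for $|j|<n$,
\[
|y_j|\leq\varepsilon\max\big(|y_{j-1}|,|y_{j+1}|\big)+\varepsilon|t-t'|+O(\varepsilon^n).
\]
Iterating, we obtain
\[
|y_j|\leq2\varepsilon|t-t'|+O(\varepsilon^n)\qquad\text{for }|j|\leq1 .
\]

Now use \eqref{orbit} at $j=0$. Both $s_0$ and $s_0'$ are within $\varepsilon^n$ of the same corner, so the left sides differ by $O(\varepsilon^n)$, and $\chi_i=\pm1$ near this corner. The functions $\Phi_0$ and $\Psi_0$ do not depend on $t_i$, since the geodesics do not return to $B_i$ within time $5\ell_0$. Hence
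\[
|t-t'|\leq C_0\big(|y_{-1}|+|y_0|+|y_1|\big)+O(\varepsilon^n)\leq\tfrac12|t-t'|+O(\varepsilon^n).
\]
So each subclass corresponds to a set of parameters of diameter $O(\varepsilon^n)$. The measure of $E$ on the line is at most $n^{O(1)}(2^{C_1}\varepsilon)^n$, which tends to zero.

\smallskip
By Steps 1 and 2, the metric $\rho_{t,1/k}$ is tame for almost all small $t$ and all large $k$.
\end{proof}

\subsection{Large exponents}

\begin{cor}\label{Exponents}
For every $\Sigma$, every $\gamma_0$ and every $n\geq4$, there is a tame metric for which $d\geq 6g-6+2n$.
\end{cor}

\begin{proof}
Remove $n$ disjoint open discs from $\Sigma$, placed so that $\gamma_0$ is essential and not peripheral in the remaining surface $\Sigma_n$. Choose a metric on $\Sigma$ for which $\Sigma_n$ has strictly convex boundary. This condition is $C^1$-open, so by Theorem \ref{Dense} we may assume that the metric is tame.

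Each class in the orbit of $\gamma_0$ under the pure mapping class group of $\Sigma_n$ has a shortest representative. By convexity it is a closed geodesic, and it is simple by \cite{FHS}. It has the type of $\gamma_0$ in $\Sigma$, and its length is comparable to the length of its class in a fixed hyperbolic metric on $\Sigma_n$. By \cite{Mir1}, the number of these geodesics of length at most $L$ is at least a positive multiple of $L^{6g-6+2n}$ for large $L$.
\end{proof}

\end{document}
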